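# The average size of the 2-Selmer group of a hyperelliptic Jacobian of even genus is 6

Claude

*Autonomous unpublished manuscript*

**Abstract.** Poonen and Rains conjectured that, for even $g$, the 2-Selmer groups of the Jacobians of the curves $y^2=f(x)$, $\deg f=2g+2$, have average size 6. We prove this over $\mathbb Q$. In particular, the average rank of the Jacobians of all genus 2 curves is at most $5/2$. We also prove that the second moment of the size of the 2-Selmer group of elliptic curves over $\mathbb Q$ is exactly 15.

## 1. Introduction

Fix $g\ge1$ and put $n=2m=2g+2$ and $N=n(n+1)/2$. We identify binary $n$-ic forms with polynomials $f=f_0X^n+\dots+f_n$. We order integral forms with discriminant $\Delta(f)\neq0$ by $|f|=\max|f_i|$. Let $C_f$ be the curve $Y^2=f(X)$, and $J_f$ its Jacobian.

**Theorem 1.** *Let $g$ be even. Over all $f$, the average of $\#\mathrm{Sel}_2(J_f)$ exists and equals $6$. Hence the limsup of the average rank of $J_f(\mathbb Q)$ is at most $5/2$.*

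**Theorem 2.** *For every $g\geq1$, the average of $\#\mathrm{Sel}_2(J_f)$ over the everywhere locally soluble $C_f$ equals $6$.*

**Theorem 3.** *When elliptic curves $E/\mathbb Q$ are ordered by height, the average of $(\#\mathrm{Sel}_2(E))^2$ equals $15$.*

Theorem 1 is Conjecture 1.8(b) of Poonen and Rains [PR] over $\mathbb Q$. Theorem 3 is the second-moment case of their Conjecture 1.1(c) for the prime 2 over $\mathbb Q$.

**Previous results.**

- Bhargava and Shankar [BS] proved that $\#\mathrm{Sel}_2(E)$ has average 3.
- For hyperelliptic curves with a marked Weierstrass or non-Weierstrass point, the average is at most 3 (Bhargava–Gross [BG]) or at most 6 (Shankar–Wang [SW]), respectively. Equality requires a tail estimate. Bhargava, Shankar and Wang [BSW2, §1] record that these estimates are unproved even over $\mathbb Q$.
- Bhargava, Shankar and Swaminathan [BSS] proved the upper bound in Theorem 3, and equality conditionally on a tail estimate. They also announced the upper bound in Theorem 2 as forthcoming work, which I have not seen.

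Thus the lower bounds in all three theorems are new. The upper bound in Theorem 1 also goes beyond that announcement, since it includes curves without local points.

**Method.** We start from an idea of Oller [Ol]. The representation of $\mathrm{PSO}_n$ on self-adjoint operators, used in [SW] for monic curves, sees only a Galois module. It can therefore count the Selmer group of a different self-dual isogeny with the same kernel. Oller finds integral representatives by placing a self-dual lattice between an ideal and its dual, and obtains the upper bound $2+4$ for an isogeny attached to $Y^2=Xf(X)$.

We apply this idea to multiplication by 2 on $J_f$, with $f$ not monic. The operators then have denominators, as in the monicised parametrisation of [Sw, BSS]. Two further ingredients are needed.

1. We control the cusp by viewing the graph of an operator as a Lagrangian subspace (§4).
2. We prove the tail estimate using Hecke's theorem that the different is a square in the class group (§5). It lets us replace the orbits above $f$ by others, to which the geometric sieve applies.

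We prove a weighted statement. A *weight system* $\psi$ consists of:

- a bounded, compactly supported, Riemann integrable function $\psi_\infty\ge0$ on $\mathbb R^{n+1}$;
- functions $\psi_p:\mathbb Z_p^{n+1}\to[0,1]$, locally constant on $\Delta\neq0$, such that for all large $p$ we have $\psi_p(f)=1$ whenever $p^2\nmid\Delta(f)$.

If $g$ is odd, we also require $\psi_v(f)=0$ whenever $C_f(\mathbb Q_v)=\emptyset$. Put
$$\psi_H(f)=\psi_\infty(f/H)\prod_p\psi_p(f),\qquad c(\psi)=\prod_v\int\psi_v(f)\,df .$$

**Theorem 4.** *For every weight system, as $H\to\infty$,*
$$\sum_{\Delta(f)\ne0}\psi_H(f)\,\#\mathrm{Sel}_2(J_f)=(6c(\psi)+o(1))H^{n+1}.$$
*The same holds if the sum is restricted to irreducible $f$.*

We will use the estimate
$$\lim_{M\to\infty}\limsup_{H\to\infty}H^{-n-1}\#\{f:\ |f|\le H,\ p^2\mid\Delta(f)\text{ for some }p>M\}=0. \tag{1}$$
For $p>\sqrt H$ this follows from [BSW1, Theorem 5], and for smaller $p$ from counting residue classes. It implies that $\sum\psi_H(f)=(c(\psi)+o(1))H^{n+1}$.

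## 2. Orbits

### Rational orbits

Let $U=\mathbb Q^n$ have the split form $\langle e_i,e_j\rangle=\delta_{i+j,n+1}$. Let $V$ be the space of self-adjoint operators on $U$, and let $G=\mathrm{PSO}(U)$. Over a field $k$ of characteristic 0, a *point* is a pair $x=(a,T)\in k^\times\times V(k)$. It lies *above* the form
$$f_x=a\det(X-T).$$
The group $G$ acts by conjugating $T$.

For $f$ separable of degree $n$, write $L=k[X]/(f)=k[\beta]$. Let $\tau:L\to k$ be the coefficient of $\beta^{n-1}$, and put $b_\alpha(y,z)=\tau(\alpha yz)$ for $\alpha\in L^\times$. Let $D_\infty$ be the divisor of $C_f$ above $X=\infty$. We use the following standard facts ([SW, §§2.1–2.3], [PSc]).

**(O1)** The stabiliser of a point above $f$ is $(\mathrm{Res}_{L/k}\mu_2)_{\mathrm{Norm}=1}/\mu_2\cong J_f[2]$. The $G(k)$-orbits above $f$ correspond to the kernel of $H^1(k,J_f[2])\to H^1(k,G)$.

**(O2)** For each point above $f$, we have $(U,\langle\,,\rangle,T)\cong(L,b_\alpha,\beta)$ for some $\alpha$. The element
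$$\alpha\in L^\times/k^\times L^{\times2}\subset H^1(k,\mathrm{Res}_{L/k}\mu_2/\mu_2)$$
is the image of the class of the orbit. It determines the orbit up to the reflection $e_m\leftrightarrow e_{m+1}$. A class with image $\alpha$ comes from an orbit if $b_\alpha$ is split.

**(O3)** The classes with trivial image are $0$ and the class $\xi_f$ of the torsor $\{P\in\mathrm{Pic}^1:2P=D_\infty\}$. If $f$ has Galois group $S_n$, then $\xi_f\ne0$.

**(O4)** Let $\mathfrak D$ be an effective divisor of degree $2d$ whose $X$-coordinates are the roots of a polynomial $u$ coprime to $f$. The Kummer class of $\mathfrak D-dD_\infty$ has image $u(\beta)$.

For a self-adjoint $T$ with distinct eigenvalues on *any* quadratic space of dimension $n$, the class $\alpha$ is defined as in (O2). Call a point *generic* if $\Delta(f_x)\neq0$ and $\alpha\notin k^\times L^{\times2}$.

Call a point *soluble* if its class lies in the Kummer image of $J_f(k)/2J_f(k)$. Over $\mathbb Q_v$ this condition is locally constant on $\Delta\ne0$, since it asks for a point on a fibre of a smooth proper family. We also need two topological facts.

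**(O5)** On $\Delta\neq0$, the map $(\gamma,x)\mapsto(\gamma x,x)$ is finite. So, over $\mathbb Q_v$, the set of $\gamma$ with $\gamma B\cap B\neq\emptyset$ is compact whenever $B\subset\{\Delta\ne0\}$ is compact. This holds for both $G$ and $\mathrm O(U)$.

**(O6)** In a fixed real quadratic space, self-adjoint operators with distinct, bounded eigenvalues have uniformly bounded orthogonal conjugates. Indeed, such an operator is an orthogonal sum of scalars and of blocks $\left(\begin{smallmatrix}s&t\\-t&s\end{smallmatrix}\right)$ for the form $\mathrm{diag}(1,-1)$.

### Integral points

For a lattice $\Lambda$ over $\mathbb Z$ or $\mathbb Z_p$, put
$$D(T)=[\Lambda+T\Lambda:\Lambda]=[\Lambda:\Lambda\cap T^{-1}\Lambda].$$
By elementary divisors, this is the least common denominator of all minors of $T$.

Call $(a,T)$ *integral* if $a$ is an integral multiple of $D(T)$. Equivalently, $a\bigwedge_i(y_i,Ty_i)$ lies in $\bigwedge^n(\Lambda\oplus\Lambda)$, where $(y_i)$ is a basis of $\Lambda$. In that case $f_x$ is integral. This description also shows that passing to a fixed commensurable lattice changes $D$ by a bounded factor. Unless we say otherwise, $\Lambda$ is the standard lattice.

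For $j\in\mathbb Z$ with $f_x(j)\ne0$, put
$$x^{(j)}=(f_x(j),T^{(j)}),\qquad T^{(j)}=(j-T)^{-1}.$$
This point lies above $f^{(j)}=X^nf(j-1/X)$. The operation is induced by $(y,z)\mapsto(jy-z,y)$ on $\Lambda\oplus\Lambda$, so it preserves integrality in both directions. It preserves $\Delta$, the curve and $L$. It also preserves the class of $\alpha$, because the new functional $\tau$ is a scalar multiple of $\tau((j-\beta)^{n-2}\,\cdot\,)$.

If $p>n$ and $f\not\equiv0 \pmod p$, then $p\nmid f(j)$ for some $0\le j\le n$.

Let $K_p\subset G(\mathbb Q_p)$ be the stabiliser of the homothety class of $\mathbb Z_p^n$. Let $m_p(x)$ be the number of $\gamma\in G(\mathbb Q_p)/K_p$ with $\gamma^{-1}x$ integral. By (O5), it is finite and locally constant on $\Delta\ne0$.

**Proposition 5.** *There is a square $\kappa\geq1$, depending only on $n$ and with no prime factor greater than $n$, with the following property. Let $k=\mathbb Q_v$, let $f$ be separable of degree $n$, and suppose that $g$ is even or $C_f(k)\neq\emptyset$.*

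*(a) The Kummer image contains $\xi_f$, and each of its elements comes from an orbit.*

*(b) If $v=p$ and $f\in\kappa\mathbb Z_p[X]$, then every soluble orbit above $f$ contains an integral point.*

*(c) Let $v=p>n$, and let $x$ be an integral point above $f$, with $p^2\nmid\Delta(f)$. Then $\mathbb Z_p^n$ is a module over the maximal order $\mathcal O_L$, the point $x$ is soluble, and $m_p(x)=1$.*

*Proof.* (a) The image of $\xi_f$ in $H^1(k,J_f)$ is $[\mathrm{Pic}^1]$. It vanishes if $C_f(k)\ne\emptyset$. If $g$ is even, it equals $[\mathrm{Pic}^{g-1}]$, which vanishes over a local field (Lichtenbaum; see [PSt, §4]).

Each coset of $2J_f(k)$ is open, hence Zariski dense, and $\mathrm{Sym}^gC_f\to\mathrm{Pic}^g$ is birational. So the coset contains a class $\mathfrak D-dD_\infty$, where $\mathfrak D$ is effective and rational, with distinct finite $X$-coordinates that are not roots of $f$. For even $g$ we take $2d=g$. For odd $g$ we take $2d=g+1$ and include one fixed general point of $C_f(k)$ in $\mathfrak D$.

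Interpolation gives
$$f=r^2-uw,\qquad \deg u=2d,\quad \deg r<2d\le m,\quad\deg w\le n-2d,$$
with $u$ coprime to $f$, and hence to $r$. By (O4) we may take $\alpha=1/u(\beta)$. In $L$ we have
$$(uy+rz)^2/u=uy^2+2ryz+wz^2=:Q(y,z).$$
If $\deg y<m-d$ and $\deg z<d$, then $Q(y,z)$ has degree at most $n-2$. So the elements $uy+rz$ form an isotropic subspace for $b_\alpha$. It has dimension $m$, since these polynomials have degree less than $n$ and $\gcd(u,r)=1$. Now apply (O2).

(b) First suppose that $p>n$. Divide $f$ by an even power of $p$ and pass to some $f^{(j)}$. We may then assume that $f=aF$, with $F$ monic in $A=\mathbb Z_p[X]$ and $v_p(a)\in\{0,1\}$.

We first make $Q$ integral. We have $Q(e)=\det(e,\Theta e)$, where
$$\Theta=\begin{pmatrix}-r&-w\\u&r\end{pmatrix},\qquad\Theta^2=f.$$
The reflexive hull of $A^2+\Theta A^2$ is $\Theta$-stable. It is projective because $A$ is regular of dimension 2, and hence free by Seshadri's theorem. Writing $\Theta$ in a basis of this module, we get $u,r,w\in A$ with $f=r^2-uw$. This changes $Q$ only by $\mathrm{GL}_2(k[X])$ and a scalar in $k^\times$.

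If $p\mid a$, then $Q$ is singular modulo $p$. Since $\mathrm{SL}_2(A)\to\mathrm{SL}_2(\mathbb F_p[X])$ is onto, we can arrange that $p\mid r$ and $p\mid w$. Over $L$, the form $Q$ is a unit times the square of a unimodular linear form. So adding an integer multiple of the second basis vector to the first makes $u(\beta)$ invertible, and $1/u(\beta)$ still represents $\alpha$.

In both cases write $r=ar_1$ and $w=aw_1$. Then $F=ar_1^2-uw_1$. The order $\mathcal O=A/(F)$ is self-dual for $b_1$. Consider its ideals
$$I=(u,ar_1)\subset I'=(u,r_1).$$
Let $e$ and $s$ be the lengths of $A/(u,a)$ and $A/(u,r_1)$. The module $\mathcal O/u=A/(u,ar_1^2)$ is finite, and the length of $A/(u,h)$ is additive in $h$. So $u\mathcal O$, $I$ and $I'$ have colengths $e+2s$, $e+s$ and $s$. Since $II'\subset u\mathcal O$, it follows that $I'$ is the dual of $I$ for $b_{1/u}$.

If $a$ is a unit, take $\Lambda=I$. Otherwise $I'/I\cong\mathbb F_p[X]/(\bar u)$, with generator $r_1$. Thus $e=\deg\bar u$ and $\deg\bar w_1=n-e$. The integer $e$ is even, because the discriminant of a split form has even valuation. Put
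$$\Lambda=I+\sum_{0\le i<e/2}\mathbb Z_p\,r_1\beta^i .$$
For $i,i'<e/2$, the reduction of $w_1X^{i+i'}$ has degree at most $n-2$. Hence
$$b_{1/u}(r_1\beta^i,r_1\beta^{i'})=\tau(w_1\beta^{i+i'})/a\in\mathbb Z_p.$$
So $\Lambda$ is an integral lattice, and it is self-dual by comparing indices. Also $[\Lambda+\beta\Lambda:\Lambda]$ divides $p$.

In either case $\Lambda$ is self-dual and $D(\beta)\mid a$. As $p$ is odd, $\Lambda$ is isometric to the standard lattice. The reflection in (O2) preserves integrality, so the given orbit contains an integral point.

Now suppose that $p\le n$. Choose a fractional $\mathcal O_L$-ideal $I$ whose $b_\alpha$-dual satisfies $pI^\vee\subset I\subset I^\vee$. The index $[I+\beta I:I]$ is the norm of the denominator ideal of $\beta$, so it divides $f_0/\kappa$ by Gauss's lemma. Such lattices lie in finitely many isometry classes. A sufficiently divisible $\kappa$ therefore absorbs the change to the standard lattice.

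(c) Passing to some $x^{(j)}$, we may assume that $a$ is a unit. Integrality then means that the lattice is stable under $\mathbb Z_p[\beta]=\mathcal O_L$. Two such lattices, both self-dual up to scalars, differ by an element $y\in L^\times$ with $y^2\in\mathbb Q_p^\times\mathcal O_L^\times$. Since $L$ has an unramified factor, $y\in\mathbb Q_p^\times\mathcal O_L^\times$. Thus $m_p(x)=1$.

We may take $\alpha\in\mathcal O_L^\times$. Over $\mathbb Q_p^{\rm nr}$, this element is a square and $f$ has a root. By (O3), the class of $x$ is unramified. Together with (a) and (b), this gives
$$\{\text{soluble classes}\}\subset\{\text{classes of integral points}\}\subset H^1_{\rm nr}(\mathbb Q_p,J_f[2]).$$
Both outer sets have $\#J_f[2](\mathbb Q_p)$ elements, so all three agree. ∎

## 3. Counting in compact regions

In this section and the next, $\Lambda$ is any unimodular $\mathbb Z$-lattice of rank $n$, $U=\Lambda\otimes\mathbb Q$, and $V$ is its space of self-adjoint operators. Multiplication by the Gram matrix identifies $V(\mathbb Z)$ with the integral symmetric matrices, and preserves $D$.

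For compact $B\subset\mathbb R^\times\times V(\mathbb R)$, let $\mathcal X(H,B)$ be the set of integral points with $(a/H,T)\in B$. The *upper density* of a family of subsets of $\mathcal X(H,B)$ is the limsup of their cardinalities divided by $H^{n+1}$.

### Denominators

Define the multiplicative function
$$\rho(a)=|a|^{-n}\#\{T\in V(\mathbb Q)/V(\mathbb Z):D(T)\mid a\}.$$
There are $p^n$ symmetric matrices of rank at most one over $\mathbb F_p$, so $\rho(p)=1$.

In general, a class in $V(\mathbb Q_p)/V(\mathbb Z_p)$ determines the sublattice $\mathbb Z_p^n\cap T^{-1}\mathbb Z_p^n$, of some cotype $\nu_1\ge\dots\ge\nu_n$. There are at most $(1-1/p)^{-n}p^{\sum(n+1-2i)\nu_i}$ sublattices of this cotype [Ma, Ch. V, §2]. Each arises from at most $p^{\sum i\nu_i}$ classes. Summing over $\sum\nu_i\le \ell$ gives $\rho(p^\ell)\le1+C/p$, with $C$ depending only on $n$.

Thus $\rho(a)\le\rho^+(a):=\prod_{p^2\mid a}(1+C/p)$, and $\rho^+$ has bounded mean square. We deduce that
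$$\#\{T\in V(\mathbb Q)/V(\mathbb Z):D(T)\le Y\}\ll Y^{n+1}\qquad(Y>0). \tag{2}$$
By Cauchy–Schwarz, we also have
$$\text{any $O(\varepsilon H)$ values of $a$ account for $O(\sqrt\varepsilon\,H^{n+1})$ points of }\mathcal X(H,B). \tag{3}$$

### Decomposition into lattice cosets

Fix a small $\eta>0$. All but $O(\eta H)+o(H)$ integers $a\asymp H$ have a prime factor $q>H^\eta$ with $q^2\nmid a$. This follows from $\sum_{p\le H^\eta}(\log p)/(p-1)\ll\eta\log H$. Fix such $a$ and $q$.

For $y\in\mathbb P^{n-1}(\mathbb F_q)$, put $V_y=V(\mathbb Z)+\mathbb Z\,yy^t/q$. This lattice has covolume $1/q$. The set $\{T:D(T)\mid a\}$ is the union of the cosets $T_0+V_y$, where $T_0$ runs over the classes with $D(T_0)\mid a/q$. These cosets overlap only in the sets $T_0+V(\mathbb Z)$, which make up a proportion $1/q$ of each coset.

The dual of $V_y$ is the lattice of integral quadratic forms that vanish at $y$ modulo $q$. There are $O(q^{1/2})$ nonzero forms with coefficients at most $q^{1/(2N)}$ in size. Each vanishes at a proportion $O(1/q)$ of the points $y$. By transference, for all but a proportion $O(q^{-1/2})$ of the $y$, the lattice $V_y$ has a reduced basis of vectors of length $O(q^{-1/(2N)})$. Call the cosets of these lattices *good*.

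Every coset has $O(q)$ points in a fixed bounded set. We conclude:

**(D)** Up to an error of upper density $O(\sqrt\eta)$, counting in $\mathcal X(H,B)$ can be done on good cosets. In the coordinates of a reduced basis, the relevant points of a good coset lie in a box with $O(q)$ points and with all sides $\gg H^{\eta/(2N)}$.

### Equidistribution

Put $d\mu_v=|a|_v^n\,da\,dT$, and let $\mathcal X_p$ be the set of integral points over $\mathbb Q_p$. Then
$$\mu_p(\mathcal X_p)=\int_{\mathbb Z_p}\rho(p^{v_p(a)})\,da=1+O(p^{-2}).$$

**Proposition 6.** *Let $\varphi_\infty$ have compact support in $\mathbb R^\times\times V(\mathbb R)$. Let $\varphi_p$ be a function on $\mathcal X_p$, identically $1$ for almost all $p$. Suppose that each $\varphi_v$ is bounded and continuous outside a null set. Then*
$$H^{-n-1}\sum_{x\ \rm integral}\varphi_\infty(a/H,T)\prod_p\varphi_p(x)\longrightarrow\prod_v\int\varphi_v\,d\mu_v .$$

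*Proof.* By approximation from above and below, we may assume that $\varphi_\infty$ is continuous, and that each $\varphi_p$ is a linear combination of $1$ and indicators of compact open sets. There is then a fixed integer $Q$ such that each $\varphi_p$ is invariant under translation by $QV(\mathbb Z_p)$.

Split each good coset into cosets of $QV_y$. On each of these, $\prod\varphi_p$ is constant, and the sum of $\varphi_\infty$ is a Riemann sum whose mesh tends to 0. So, uniformly for the $a$ considered above, the sum over $T$ is
$$|a|^n\Big(\int\varphi_\infty(a/H,T)\,dT\,\prod_ph_p(a)+o(\rho(a))\Big),\qquad h_p(a)=|a|_p^n\int_{D(T)\mid a}\varphi_p(a,T)\,dT .$$

Each $h_p$ is bounded and locally constant on $\mathbb Z_p\setminus\{0\}$. For almost all $p$ it equals $\rho(p^{v_p(a)})$, which is 1 unless $p^2\mid a$. As in (3), dropping the factors with $p>P$ changes the sum over $a$ by $O(P^{-1/2}H^{n+1})$. The Chinese remainder theorem evaluates the truncated sum. Now let $P\to\infty$ and $\eta\to0$. ∎

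**Corollary 7.** *For the standard split lattice, all $x\in\mathcal X(H,B)$ outside a set of density $0$ are generic, have $f_x$ irreducible, and satisfy $J_{f_x}[2](\mathbb Q)=0$.*

*Proof.* Let $p>n$. Facts (O1) and (O2) hold over $\mathbb F_p$. By Lang's theorem, each separable monic polynomial of degree $n$ is the characteristic polynomial of $\#G(\mathbb F_p)\asymp p^{N-n}$ elements of $V(\mathbb F_p)$. Above a split polynomial there are $2^{2g}$ orbits of equal size, and only one has trivial $\alpha$.

Hence each of the following conditions modulo $p$, with $p\nmid a$, has $\mu_p$-measure $\gg1$:

- $f_x$ is split and separable, and $\alpha$ is nontrivial;
- $f_x$ is irreducible;
- $f_x$ has factorisation type $(1,n-1)$.

These imply the three assertions, respectively. Apply Proposition 6 with more and more primes. ∎

### The geometric sieve

Let $\mathcal Z\subset V$ be the locus where $T$ has at most $n-2$ distinct eigenvalues, or has minimal polynomial of degree less than $n$.

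In characteristic 0 or $p>n$, this locus is closed of codimension at least 2. Indeed, over an algebraically closed field, similar self-adjoint operators are orthogonally conjugate. So each characteristic polynomial carries finitely many orbits, each of dimension at most $N-n$. The polynomials with at most $n-2$ distinct roots form a family of dimension $n-2$. Those with $n-1$ distinct roots form a family of dimension $n-1$, and the points of $\mathcal Z$ above them have stabiliser containing $\mathrm O_2$.

We need a uniform form of Ekedahl's sieve [Ek].

**Lemma 8.** *Consider at most $A$ polynomials in $\mathbb Z[z_1,\dots,z_N]$, of degree at most $A$ and with coefficients at most $Y^A$ in size. Let $\mathcal P$ be a set of primes greater than $Y$. Suppose that their common zero locus has codimension at least $2$ over $\mathbb Q$ and over $\mathbb F_p$ for each $p\in\mathcal P$.*

*In any box inside $[-Y^A,Y^A]^N$ with sides at least $Y$, the proportion of points that are common zeros modulo some $p\in\mathcal P$ is $O_{A,N}(1/Y)$.*

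*Proof.* We use induction on $N$. For $N\le1$ the locus is empty. Write $z=(z',z_N)$.

The coefficients of the polynomials with respect to $z_N$ satisfy the hypotheses in $N-1$ variables, with a larger $A$. So we may discard the $z'$ at which they all vanish modulo some $p\in\mathcal P$. The projection of the zero locus in characteristic 0 lies in a hypersurface of bounded degree. We discard the $z'$ on this hypersurface as well.

For each remaining $z'$, the specialised polynomials are coprime in $\mathbb Q[z_N]$. By Cramer's rule, their ideal in $\mathbb Z[z_N]$ contains a nonzero integer of size $Y^{O(1)}$. So only $O(1)$ primes of $\mathcal P$ can occur. Each allows at most $A$ residues for $z_N$. ∎

**Proposition 9.** *Let $\delta>0$ and $M>n$. The following hold in $\mathcal X(H,B)$, with implied constants depending only on $\Lambda$ and $B$.*

*(a) The points with $T\bmod p\in\mathcal Z$ for some $p>H^\delta$, $p\nmid a$, have density $0$.*

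*(b) The points with $p^2\mid\Delta(f_x)$ for some $M<p\le H^\delta$, $p\nmid a$, have upper density $O(1/M+\sqrt\delta)$.*

*(c) The points with $f_x\equiv0\pmod p$ for some $p>M$ have upper density $O(1/M)$.*

*Proof.* (a) The coordinate map of a good coset has bounded coefficients in $a^{-1}\mathbb Z$, and is invertible over $\mathbb Z_p$ for $p\nmid a$. Pull back equations for $\mathcal Z$, clear denominators, and apply Lemma 8 with $Y=H^{\min(\delta,\eta/(3N))}$. By (D), the upper density is $O(\sqrt\eta)$. Let $\eta\to0$.

(b) The condition $p^2\mid\operatorname{disc}\det(X-T)$ has measure $O(p^{-2})$ in $V(\mathbb Z_p)$. Over $\mathcal Z(\mathbb F_p)$ this follows from the codimension. Off $\mathcal Z$, the characteristic polynomial map is smooth, since $1,T,\dots,T^{n-1}$ are independent. Moreover, the discriminant hypersurface is smooth at polynomials with $n-1$ distinct roots.

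Take $\eta=5N\delta$ in (D). The boxes then have sides at least $p^2$, so each $p$ contributes a proportion $O(p^{-2})$. Sum over $p$.

(c) Such a prime divides both $a$ and $a\operatorname{tr}T$. If $p^2\nmid a$, the second condition holds for a proportion $O(1/p)$ of the residues $pT\bmod p$ of rank at most one. So the count is
$$\ll H^n\sum_{p>M}\Big(\frac1p\sum_{a\asymp H,\ p\mid a}\rho^+(a)+\sum_{a\asymp H,\ p^2\mid a}\rho^+(a)\Big)\ll \frac{H^{n+1}}M. \qquad ∎$$

## 4. The cusp

Let $\mathbf G$ be $\mathrm O(U)$ or $\mathrm{PSO}(U)$. Let $\Gamma\subset\mathbf G(\mathbb Q)$ be the stabiliser of the homothety class of $\Lambda$. For compact $B$, let $N_H(\gamma)$ be the number of generic points in $\mathcal X(H,\gamma B)$.

**Proposition 10.** *There is an integrable function $\Psi$ on $\Gamma\backslash\mathbf G(\mathbb R)$ such that $N_H(\gamma)\le\Psi(\gamma)H^{n+1}$ for all $\gamma$ and all $H\geq1$.*

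The proof is an elementary analogue of the constant term computation for Eisenstein series, which is used to count rational points on flag varieties in [FMT].

*Proof.* **Step 1: reduction theory.** Let $r$ be the Witt index of $U$. By [Bo], the quotient is covered by finitely many Siegel sets of the following form.

There is a rational basis $e_1,\dots,e_n$ in which $(e_i,e_{n+1-i})$, for $i\le r$, are mutually orthogonal hyperbolic pairs, and the other vectors span their orthogonal complement. The elements of the Siegel set are $\mathrm{diag}(t_i^{-1})\gamma_0$, where $\gamma_0$ lies in a compact set and
$$t_i=s_is_{i+1}\cdots s_r,\qquad t_{n+1-i}=t_i^{-1},\qquad 0<s_i\le1\qquad(i\le r).$$
The other $t_i$ equal 1. When $r=m$, we arrange $t_m\le1$ by interchanging $e_m$ and $e_{m+1}$ if necessary. After integrating out the compact variables, Haar measure is bounded by a constant times
$$\prod_{i\le r}t_i^{\,n-2i}\,d^\times t=\prod_{\ell\le r}s_\ell^{\,\ell(n-\ell-1)}\,d^\times s. \tag{4}$$

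Give $U\otimes\mathbb R$ the Euclidean metric in which the $e_i$ are orthogonal of lengths $t_i$. The operators counted by $N_H(\gamma)$ have bounded norm for this metric.

**Step 2: Lagrangians.** Give $U\oplus U$ the symplectic form $\omega((y,z),(y',z'))=\langle y,z'\rangle-\langle z,y'\rangle$. The graph $\Pi$ of $T$ is Lagrangian.

Put $b_{2i-1}=(e_i,0)$ and $b_{2i}=(0,e_i)$ for $i\le r$ and for $i>n-r$. Complete these by a rational symplectic basis of the middle block, so that $\omega(b_i,b_j)=\pm\delta_{i+j,2n+1}$. Up to bounded distortion, the $b_j$ are orthogonal of lengths $\lambda_j$, where $\lambda_{2i-1}=\lambda_{2i}=t_i$.

Let $\mathcal L=\bigoplus\mathbb Zb_j$. It is commensurable with $\Lambda\oplus\Lambda$, the operator $T$ is bounded, and $\prod t_i=1$. Hence
$$\operatorname{covol}(\Pi\cap\mathcal L)\ll D(T).$$

Let $I$ be the set of positions of last nonzero coordinates of vectors in $\Pi$. By isotropy, $I$ contains exactly one of $j$ and $2n+1-j$ for each $j$. Let $b_j^*=\pm b_{2n+1-j}$, with $\omega(b_j,b_j^*)=1$. The reduced echelon basis of $\Pi$ is
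$$b_i+\sum_{j\in I}R_{ij}b_j^*\qquad(i\in I).$$
Here $R$ lies in the space $V_I$ of symmetric matrices supported on $i+j>2n+1$. On this support, $\lambda_i\lambda_j\ge1$.

Put $\tilde R_{ij}=R_{ij}/(\lambda_i\lambda_j)$, $h(R)=\det(1+R^2)^{1/2}$ and $\lambda_I=\prod_{i\in I}\lambda_i$. Then
$$\operatorname{covol}(\Pi\cap\mathcal L)=D(R)\,\lambda_I\,h(\tilde R).$$

The function $h$ changes by a bounded factor under bounded translations. The function $h^{-n-1}$ is integrable on the real symmetric matrices: pass to eigenvalues $z_i$ and use $\prod_{i<j}|z_i-z_j|\le\prod_i(1+z_i^2)^{(n-1)/2}$. Comparing integrals with sums over integer points shows that it is also integrable on $V_I(\mathbb R)$.

Now apply (2) in each unit cube of $V_I(\mathbb R)$. The number of $T$ with the given $I$ and with $D(T)\le Y$ is
$$\ll\Big(\frac Y{\lambda_I}\Big)^{n+1}\sum_{R\in V_I(\mathbb Z)}h(\tilde R)^{-n-1}\ll\Big(\frac Y{\lambda_I}\Big)^{n+1}\prod_{i+j>2n+1}\lambda_i\lambda_j=Y^{n+1}\prod_{i+j\le 2n}(\lambda_i\lambda_j)^{-1}. \tag{5}$$
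The products run over $i\le j$ in $I$. The equality uses $\prod_{i\le j}\lambda_i\lambda_j=\lambda_I^{n+1}$.

**Step 3: genericity.** For $\ell\le r$, let $W_\ell$ be the span of $e_1,\dots,e_\ell$. Put
$$c_\ell=\#(I\cap[1,2\ell])=\dim(W_\ell\cap T^{-1}W_\ell).$$
The exponent of $s_\ell$ in $\lambda_j$ is $1$ for $j\le2\ell$, is $-1$ for $j>2n-2\ell$, and is $0$ otherwise. The set $I$ has $n-2\ell$ elements in the middle range. So the exponent of $s_\ell$ in (5) is
$$-c_\ell(c_\ell+1+n-2\ell).$$

A self-adjoint operator with distinct eigenvalues has no isotropic eigenvector. Hence $c_\ell\le\ell-1$. For $\ell<m$, the total exponent of $s_\ell$ in (4) and (5) is therefore at least
$$\ell(n-\ell-1)-(\ell-1)(n-\ell)=n-2\ell\ge2 .$$

Suppose that $\ell=m$ and $c_m=m-1$. Imposing $m-1$ successive linear conditions gives $y\neq0$ with $y,Ty,\dots,T^{m-1}y\in W_m$. In the model $(L,b_\alpha,\beta)$, this gives $\tau(\alpha y^2\beta^i)=0$ for $0\le i\le n-2$. Hence $\alpha y^2\in\mathbb Q$. It is nonzero because $L$ is reduced, and this contradicts genericity. So $c_m\le m-2$, and the total exponent of $s_m$ is at least $m(m-1)-(m-2)(m-1)\ge2$.

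Finally, write $|a|=bD(T)$, and sum (5) with $Y=O(H/b)$ over $b\geq1$ and over $I$. The resulting bound for $H^{-n-1}N_H$ is independent of $H$. Its integral is $\ll\int\prod s_\ell^2\,d^\times s<\infty$. ∎

## 5. The tail estimate

For irreducible $f$, write $K=\mathbb Q(\beta)$ and $h_2(f)=\#\mathrm{Cl}(K)[2]$.

**Proposition 11.** *Fix $\delta,A>0$ and a compact set $\Omega$ of real forms with $f_0\ne0$. Let $\mathcal W_H$ be the set of irreducible integral $f\in H\Omega$ such that:*

- *at most $A$ primes satisfy $p^2\mid\Delta(f)$;*
- *for some $p>H^\delta$ with $p\nmid f_0$, the order $\mathbb Z_p[\beta]$ is not maximal.*

*Then $\sum_{f\in\mathcal W_H}h_2(f)=o(H^{n+1})$.*

*Proof.* Hecke's theorem [He, Theorem 176] says that the class of the different $\mathfrak d$ is a square in $\mathrm{Cl}(K)$. So exactly $h_2(f)$ ideal classes $[I]$ satisfy $[I]^2=[\mathfrak d^{-1}]$.

For each such class, choose $I$ and $c\in K^\times$ with $cI^2=\mathfrak d^{-1}$. The form $\mathrm{Tr}(cyz)$ makes $I$ a unimodular lattice, and multiplication by $\beta$ is a self-adjoint operator $T$. By Gauss's lemma, $D(T)\mid f_0$. Thus $(f_0,T)$ is an integral point above $f$ for one of the finitely many unimodular lattices $\Lambda$ of rank $n$. We make three observations.

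*Distinct classes give distinct $\mathrm O(\Lambda)$-orbits.* An isomorphism of lattices that commutes with $\beta$ is $K$-linear.

*At most $2^A$ classes give points that are not generic.* For two such classes, $c/c'\in\mathbb Q^\times K^{\times2}$. So they differ by the class of an ideal $\mathfrak b$ with $\mathfrak b^2=(b)$, where $b$ is a squarefree positive integer. Every prime dividing $b$ has only even ramification indices in $K$. Its square therefore divides $\operatorname{disc}K$, and hence $\Delta(f)$.

*At the prime $p$ of the statement, $T\bmod p$ lies in $\mathcal Z$.* Otherwise $I/pI$ is a cyclic $\mathbb F_p[T]$-module. By Nakayama's lemma, $I\otimes\mathbb Z_p$ is then free of rank one over $\mathbb Z_p[\beta]$, so its multiplier ring is $\mathbb Z_p[\beta]$. But its multiplier ring is the maximal order.

Let $N'_H(\gamma)$ count the generic points of $\mathcal X(H,\gamma B)$ that lie in $\mathcal Z$ modulo some prime $p>H^\delta$ with $p\nmid a$. By (O6), we can choose $B$ so that $\operatorname{vol}\{\gamma:\gamma^{-1}x\in B\}\ge1$ for every real $x$ above $\Omega$ with $\Delta\ne0$. Stabilisers in $\mathrm O(\Lambda)$ have order at most $2^n$. Unfolding gives
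$$\sum_{f\in\mathcal W_H}h_2(f)\le2^A\#\mathcal W_H+2^n\sum_\Lambda\int_{\mathrm O(\Lambda)\backslash\mathrm O(\Lambda\otimes\mathbb R)}N'_H(\gamma)\,d\gamma .$$

The first term is $o(H^{n+1})$ by (1). For each fixed $\gamma$, Proposition 9(a) gives $N'_H(\gamma)=o(H^{n+1})$. Proposition 10 and dominated convergence finish the proof. ∎

From now on, $\Lambda$ is again the standard split lattice.

**Theorem 12 (tail estimate).** *For compact $B$, the upper density of the points $x\in\mathcal X(H,B)$ with $p^2\mid\Delta(f_x)$ for some $p>M$ tends to $0$ as $M\to\infty$.*

*Proof.* Fix $\varepsilon>0$. We discard three sets of points, each of upper density $O(\varepsilon)$.

1. By Proposition 6, we may shrink $B$ so that $\Delta(f_x)$ and $f_x(0),\dots,f_x(n)$ do not vanish on it. Then all the points $x^{(j)}$, $0\le j\le n$, lie in $\mathcal X(H,B')$ for some compact $B'$.
2. Choose $M$ large and $\delta$ small, in terms of $B'$ and $\varepsilon$. Discard $x$ if some $x^{(j)}$ lies in one of the three sets of Proposition 9. By Corollary 7, we may also discard $x$ if $f_x$ is reducible.
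3. Choose $\ell$ large. By Proposition 6, we may discard $x$ if $v_p(a\Delta(f_x))>\ell$ for some $p\le M$.

Call a remaining point *bad* if $p^2\mid\Delta(f_x)$ for some $p>M$. It suffices to show that there are $o(H^{n+1})$ bad points. Implied constants may now depend on all the choices above.

Let $x$ be bad and let $f=f_x$. Let $S$ consist of the primes $p\le M$ and the primes with $p^2\mid\Delta(f)$. For each $p\in S$ with $p>M$, the form $f$ is nonzero modulo $p$. Choose $j=j(f,p)$ with $p\nmid f(j)$. By step 2, we have $p>H^\delta$ and $T^{(j)}\bmod p\notin\mathcal Z$. In particular, $\#S=O(1)$.

Modulo such a prime, $f^{(j)}$ has one double root and no other repeated root. So the order $\mathcal O_p=\mathbb Z_p[(j-\beta)^{-1}]$ is the product of an étale algebra and a quadratic order whose discriminant is divisible by $p^2$. As $p$ is odd, it is not maximal. Hence $f^{(j)}\in\mathcal W_H$, for suitable fixed $A$ and $\Omega$.

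By Proposition 11, it now suffices to show that only $O(h_2(f))$ bad points lie above a given $f$.

Each such point identifies $\mathbb Z^n$ with a lattice $I\subset K$ that is self-dual for some $b_\alpha$, with $T$ acting as $\beta$. For $p\notin S$, Proposition 5(c) shows that $I_p$ is a fractional ideal of the maximal order. So the valuations of $\alpha$ outside $S$ are determined modulo 2 by $f$. By the $S$-unit theorem, this leaves at most $2^{n+n\#S}h_2(f)$ classes in $K^\times/K^{\times2}$.

Fix a representative $\alpha$ of one class. We bound the number of lattices $I$ locally.

- If $p\notin S$, self-duality determines $I_p$.
- If $p\in S$ and $p>M$, then $I_p$ is free of rank one over $\mathcal O_p$, because $T^{(j)}\bmod p\notin\mathcal Z$. Two self-dual such lattices differ by an element of $((K\otimes\mathbb Q_p)^\times/\mathcal O_p^\times)[2]$. This group has order at most $4^n$, because $(K\otimes\mathbb Q_p)^\times$ is the product of a pro-$p$ group and at most $2n$ cyclic groups.
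- If $p\le M$, step 3 puts all our points in a fixed compact subset of $\mathcal X_p\cap\{\Delta\neq0\}$. Points with the same $\alpha$ are conjugate under $\mathrm O(U)(\mathbb Q)$. By (O5), the conjugating elements lie in a fixed compact subset of $\mathrm O(U)(\mathbb Q_p)$. So there are $O(1)$ choices for $I_p$.

Thus there are $O(h_2(f))$ pairs $(\alpha,I)$. Two points with the same pair differ by an element of $\mathrm O(\Lambda)$. By step 1 and (O5), this element lies in a fixed compact subset of $\mathrm O(U)(\mathbb R)$. So each pair comes from $O(1)$ points. ∎

## 6. Proof of Theorem 4

**Reductions.** Replacing $f$ by $\kappa f$ does not change the curve. By the product formula, it does not change $c(\psi)$. So we may assume that each $\psi_p$ is supported on $\kappa\mathbb Z_p^{n+1}$.

We may also assume that $\psi_\infty$ has compact support in $\{f_0\ne0\}$. Indeed, a partition of unity and the substitutions $f\mapsto f^{(j)}$ then give the theorem whenever $\psi_\infty$ vanishes near the origin. Summing over dyadic shells shows that the forms with $|f|\le\varepsilon H$ contribute $O((\varepsilon H)^{n+1})$. This gives the general case.

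**Test functions.** Fix an invariant top-degree form $\omega_G$ on $G$ over $\mathbb Q$. Use the measure $|\omega_G|_\infty$ on $G(\mathbb R)$, and the Haar measure on $G(\mathbb Q_p)$ that gives $K_p$ volume 1.

By (O6), there is a continuous, compactly supported $\chi\ge0$ on $\mathbb R^\times\times V(\mathbb R)$ whose orbital integrals are bounded below on the orbits with $\Delta\ne0$ above the support of $\psi_\infty$. On soluble points, required to be integral when $v=p$, define
$$\varphi_\infty(x)=\frac{\psi_\infty(f_x)\chi(x)}{\int_{G(\mathbb R)}\chi(\gamma^{-1}x)\,d\gamma},\qquad\varphi_p(x)=\frac{\psi_p(f_x)}{m_p(x)} .$$
Set $\varphi_v=0$ elsewhere.

These functions are bounded and continuous outside a null set. By Proposition 5, the orbital integral of $\varphi_v$ is $\psi_v(f)$ on each soluble orbit above $f$, and is 0 on the other orbits. Also $0\le\varphi_p\le1$. For large $p$, we have $\varphi_p=1$ on the integral points with $p^2\nmid\Delta$.

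**Unfolding.** The split adjoint group $G$ satisfies the Hasse principle for $H^1$, has class number one, and has Tamagawa number 4 (see [PlR], [SW]). Suppose that $\psi_H(f)\neq0$. By (O1), (O3) and Proposition 5(a), the generic, everywhere locally soluble $G(\mathbb Q)$-orbits above $f$ correspond to $\mathrm{Sel}_2(J_f)\setminus\{0,\xi_f\}$. Unfolding the adelic orbital integrals gives
$$\sum_f\psi_H(f)\,\#\big(\mathrm{Sel}_2(J_f)\setminus\{0,\xi_f\}\big)=\int_{\Gamma\backslash G(\mathbb R)}\Sigma_H(\gamma)\,d\gamma, \tag{6}$$
where
$$\Sigma_H(\gamma)=\sum_{x\ \rm generic}\#J_{f_x}[2](\mathbb Q)\;\varphi_\infty(a/H,\gamma^{-1}T\gamma)\prod_p\varphi_p(x).$$

Fix $\gamma$. By Corollary 7, we may drop the genericity condition and the factor $\#J_{f_x}[2](\mathbb Q)$. By Theorem 12, truncating the product to $p\le M$ causes an error whose upper density tends to 0 as $M\to\infty$. Proposition 6 therefore gives
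$$H^{-n-1}\Sigma_H(\gamma)\longrightarrow\prod_v\int\varphi_v\,d\mu_v .$$
By Proposition 10, we may pass to the limit inside (6).

**Local masses.** Let $\mathbf c$ denote the coefficients of $\det(X-T)$. On a separable fibre, the invariant form $dT/d\mathbf c$ pulls back to $\mathcal J(\mathbf c)\,\omega_G$ on $G$.

The function $\mathcal J$ is a unit on the complement of the discriminant hypersurface. So it is a constant times a power of the discriminant. It has weighted degree $N-(1+\dots+n)=0$, and is therefore a constant in $\mathbb Q^\times$.

Since $df=|a|_v^n\,da\,d\mathbf c$, we obtain
$$\int\varphi_v\,d\mu_v=|\mathcal J|_v\,\sigma_v\int\psi_v(f)\,\frac{\#\big(J_f(\mathbb Q_v)/2J_f(\mathbb Q_v)\big)}{\#J_f[2](\mathbb Q_v)}\,df ,$$
where $\sigma_\infty=1$ and $\sigma_p=\int_{K_p}|\omega_G|_p$. The ratio in the integrand equals $|2|_v^{-g}$. By the product formula, (6) divided by $H^{n+1}$ tends to
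$$\operatorname{vol}(\Gamma\backslash G(\mathbb R))\prod_p\sigma_p\cdot c(\psi)=4c(\psi).$$

By Proposition 5(a), both $0$ and $\xi_f$ lie in $\mathrm{Sel}_2(J_f)$ whenever $\psi_H(f)\ne0$. By (O3) and Hilbert irreducibility, they are distinct for all but $o(H^{n+1})$ forms. By (1), they contribute $(2c(\psi)+o(1))H^{n+1}$. The total is $(6c(\psi)+o(1))H^{n+1}$.

Restricting to irreducible $f$ changes neither part, by Corollary 7 and Hilbert irreducibility. ∎

## 7. Proofs of Theorems 1–3

**Theorem 1.** Take $\psi_\infty$ to be the indicator of $[-1,1]^{n+1}$, and take all $\psi_p=1$. The rank of $J_f(\mathbb Q)$ is at most $s=\dim\mathrm{Sel}_2(J_f)$, and $s\le1+2^s/4$. This gives the bound $5/2$. ∎

**Theorem 2.** Multiply these weights by the indicators of $C_f(\mathbb Q_v)\neq\emptyset$. For large $p$ with $p^2\nmid\Delta(f)$, the Weil bound and Hensel's lemma give a $\mathbb Q_p$-point. So this is a weight system, and $c(\psi)>0$. ∎

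**Theorem 3.** Write $s(E)=\#\mathrm{Sel}_2(E)$. The average of $s(E)$ is 3 by [BS]. The limsup of the average of $s(E)^2$ is at most 15 by [BSS, Theorem 1.1]. It remains to show that the liminf of the average of $(s(E)-1)s(E)$ is at least 12.

We recall the following from [BS, §§2–3]. The nonzero elements of $\mathrm{Sel}_2(E)$ correspond to the $\mathrm{PGL}_2(\mathbb Q)$-orbits of locally soluble binary quartics $f$ with invariants $2^4I(E)$ and $2^6J(E)$ and with no rational linear factor. For these, $J_f\cong E$. Every soluble $p$-adic orbit with such invariants has an integral representative, and real orbits of bounded height have bounded representatives.

Define weights $\psi_v$ on quartics by the recipe of §6, for the group $\mathrm{PGL}_2$. The orbital integral of $\psi_p$ is then the indicator of the soluble orbits whose invariants satisfy the local condition at $p$ for coming from some $E$. The orbital integral of $\psi_\infty$ is the indicator of the soluble orbits of height less than 1, with height normalised to agree with that of $E$.

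For $p\ge5$ and $p^2\nmid\Delta(f)$, we have $\psi_p(f)=1$ [BS, Proposition 3.18]. So $\psi$ is a weight system. The mass computation in [BS, §3], which yields the Tamagawa number 2 of $\mathrm{PGL}_2$, says that
$$\operatorname{vol}\big(\mathrm{PGL}_2(\mathbb Z)\backslash\mathrm{PGL}_2(\mathbb R)\big)\,c(\psi)H^5\sim2\,\#\{E:\mathrm{ht}(E)<H^6\}.$$

Unfolding as in (6), and keeping only irreducible quartics, gives
$$\sum_{\mathrm{ht}(E)<H^6}(s(E)-1)s(E)\ \ge\int_{\mathrm{PGL}_2(\mathbb Z)\backslash\mathrm{PGL}_2(\mathbb R)}\ \sum_{f\ \rm irreducible}\psi_\infty(\gamma^{-1}f/H)\prod_p\psi_p(f)\;s(J_f)\,d\gamma .$$
For each fixed $\gamma$, Theorem 4 with $g=1$ shows that the inner sum is $(6c(\psi)+o(1))H^5$. By Fatou's lemma, the required liminf is at least $6\cdot2=12$. ∎
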